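\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Hc}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\e}{\varepsilon}
\newcommand{\opt}{\mathit{opt}}
\newcommand{\Top}{\mathsf{Top}}
\newcommand{\POS}{\mathsf{POS}}
\newcommand{\prev}{\mathsf{prev}}
\newcommand{\lev}{\mathsf{lev}}

\title{Improved Approximation Algorithms for\\ Minimum-Norm and Ordered $k$-Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In minimum-norm $k$-clustering one opens $k$ facilities in a metric space so as to minimize a given monotone, symmetric norm of the distances of $n$ clients to the open facilities. Chakrabarty and Swamy (STOC 2019) gave a $(408+\e)$-approximation, and a $(5+\e)$-approximation for the special case of ordered $k$-median. To our knowledge neither factor has been improved since. We prove the following.
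\begin{itemize}[noitemsep]
\item For every monotone, symmetric norm there is a randomized polynomial-time $(7+\e)$-approximation.
\item For every such norm, the factor $3+\e$ is attained in randomized quasi-polynomial time with $k$ facilities, and in deterministic polynomial time with $k+O(\log n)$ facilities.
\item For ordered $k$-median, and for the maximum of any fixed number of ordered norms, the factor $3+\e$ is attained in randomized polynomial time with $k$ facilities.
\end{itemize}
The algorithms allow an arbitrary set of candidate facilities, and in that setting the factor $3$ is optimal. When the candidates are exactly the clients, we show that beating $1+\sqrt2$ is Unique-Games-hard, so the factor $2$ for $k$-center does not extend to all norms. The main tool is a deterministic LP rounding that meets $m$ convex budget constraints at once, with distances stretched by $3+\e$, using $O(m)$ extra facilities.
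\end{abstract}

\section{Introduction}

A set of open facilities gives every client a cost, its distance to the set, and a clustering objective is a rule for turning these costs into one number. The sum gives $k$-median. The maximum gives $k$-center, which is called $k$-supplier when the candidate facilities differ from the clients. Chakrabarty and Swamy~\cite{CS19} proposed allowing any monotone, symmetric norm, and obtained constant factors for this problem and for its analogue in load balancing.

Their load-balancing factor has since been lowered to $2+\e$~\cite{IS21}. Their clustering factor is $408+\e$, and a recent account~\cite{PS26} lists it as the only polynomial-time guarantee with $k$ facilities. On the other side, $k$-supplier is NP-hard to approximate within any factor below $3$~\cite{HS86}.

\emph{We show that $3$ is the right factor for arbitrary monotone, symmetric norms in quasi-polynomial time, and for ordered norms in polynomial time.} In detail, our results are as follows.

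\begin{itemize}[leftmargin=12pt]
\item {\bf Arbitrary norms.} \emph{We give a polynomial-time $(7+\e)$-approximation and a quasi-polynomial-time $(3+\e)$-approximation. We also obtain the factor $3+\e$ in polynomial time with $k+O(\log n)$ facilities} (Theorem~\ref{thm:norm}). Taking many distant copies of a hard $k$-supplier instance shows that the lower bound of $3$ survives $O(\log n)$ extra facilities. We need only a value oracle for the norm, whereas~\cite{CS19} optimizes over its unit ball.

\item {\bf Ordered norms.} These are the nonnegative combinations of the norms $\Top_\ell$, where $\Top_\ell$ sums the $\ell$ largest coordinates. Constant factors for the resulting \emph{ordered $k$-median} problem were found in~\cite{BSS18,CS18}. The best factor we know of, even for a single $\Top_\ell$ norm, is $5+\e$~\cite{CS19}. \emph{We give a polynomial-time $(3+\e)$-approximation, which extends to the maximum of a fixed number of ordered norms} (Theorem~\ref{thm:ordered}).

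\item {\bf Facilities equal to clients.} This is the setting in which~\cite{CS19} states its theorems, and our algorithms apply to it. Here $k$-center gives a lower bound of only $2$. \emph{Under the Unique Games Conjecture, we rule out every factor below $1+\sqrt2$, already for the maximum of two ordered norms} (Theorem~\ref{thm:hard}).
\end{itemize}

Two questions remain open. We do not obtain the factor $3+\e$ for an arbitrary norm with both polynomial time and exactly $k$ facilities. We also do not locate the threshold within $[1+\sqrt2,3]$ when facilities equal clients.

\medskip\noindent{\bf Other related work.}
The closest work in technique is that of Byrka, Guo, Hu, Li, Wan and Wang~\cite{BGH26}, who approximate the sum of $p$th powers of distances within $(3^p+1)/2+\e$ for fixed $p$. They repeatedly open a random fractional facility and erase its neighbors, and they split neighborhoods that are too large. We borrow both ideas. The $(1+2/e+\e)$-approximation for $k$-median announced in~\cite{OAIa} builds on the same process. Opening a few extra facilities and then removing them is due to Li and Svensson~\cite{LS16}. Cohen-Addad et al.~\cite{CGLSS25} do so with logarithmically many extra facilities, treating ``stable'' instances separately. These reductions concern sum objectives and do not cover the maximum.

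For general norms, the factor $3+\e$ was known in time exponential in $k$~\cite{DLP25}, and with $O(k\log n)$ facilities~\cite{GMS23}. Pulyassary and Swamy~\cite{PS26} obtain a constant factor with $O(k)$ facilities by adaptive sampling.

\section{Technical overview and organization}

\noindent{\bf Convex budgets and requests (Sections~\ref{sec:reduce} and~\ref{sec:proxy}).}
Following~\cite{CS19}, we replace the norm by $m$ constraints of the form $\sum_j g(d(j,S))\le1$ with $g$ convex. Here $m=O(\log n)$ in general and $m=1$ for an ordered norm. Each constraint becomes a bound on the weight of unserved \emph{requests}, where a request asks for a facility within a given radius of a client. We may serve a request at three times its radius.

\medskip\noindent{\bf Rounding with $O(m)$ extra facilities (Section~\ref{sec:round}).}
A process in the style of~\cite{BGH26} controls the number of facilities and all $m$ costs in expectation. The difficulty is to control them in a single outcome. The functions $g$ can be arbitrarily steep, so we cannot fall back on a worse constant for even a small fraction of the clients. We design the process, and perturb the costs slightly, so that the expected decrease of each cost exceeds its expected increase by a constant factor. This margin absorbs the second-order terms of a barrier potential, and a greedy choice of steps then succeeds.

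\medskip\noindent{\bf Exactly $k$ facilities at no loss (Section~\ref{sec:exact}).}
Suppose that many pairs of optimal facilities can each be replaced cheaply by one facility. Then we guess $O(m)$ replacements, which pays for the extra facilities. Otherwise the optimum satisfies strong packing constraints, apart from $O(m)$ facilities. Together with a random sample of requests, these constraints force every fractional solution to split into independent unit classes, which we round without extra facilities.

\medskip\noindent{\bf Exactly $k$ facilities in polynomial time (Section~\ref{sec:merge}).}
For $m=O(\log n)$ this guessing is quasi-polynomial. As an alternative, we use color coding to turn any $\alpha$-approximate solution with $k+O(\log n)$ facilities into a $(2\alpha+1+\e)$-approximate one with $k$ facilities. The lower bound is proved in Section~\ref{sec:hard}.

\section{Preliminaries}

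An instance $\I$, of encoding length $|\I|$, consists of a set $\D$ of $n$ clients, a set $\F$ of facilities, a metric $d$ on $\D\cup\F$, and an integer $k\ge1$. Points may be co-located. For $S\subseteq\F$ let $\vec d(S)=(d(j,S))_{j\in\D}$. Given a monotone, symmetric norm $f$, we seek $S$ with $|S|\le k$ minimizing $f(\vec d(S))$. The optimum value is $\opt$. The case $\opt=0$ is easy to detect and solve, so we exclude it. An ordered norm is a function $\sum_\ell\omega_\ell\Top_\ell$ with $\omega\ge0$ and $\omega\neq0$.

We fix a rational $\e\in(0,1/10]$. The constant in $O(\e)$ is absolute. All other hidden constants, and the degrees of polynomials, may depend on $\e$. Randomized algorithms succeed with probability at least $1/2$, which can be boosted by repetition. We write $x^+=\max\{x,0\}$ and $y(X)=\sum_{i\in X}y_i$.

\begin{claim}\label{clm:major}
Let $u,v\in\R^n_+$ and $\lambda\ge1$. Of the following statements, (i) implies (ii) and (ii) implies (iii).
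\begin{enumerate}[(i),nosep]
\item $|\{j:u_j>x\}|\le\lambda\,|\{j:v_j>x\}|$ for all $x\ge0$.
\item $\Top_\ell(u)\le\lambda\Top_\ell(v)$ for all $\ell$.
\item $f(u)\le\lambda f(v)$ for every monotone, symmetric norm $f$.
\end{enumerate}
\end{claim}
\begin{proof}
The first implication follows from $\Top_\ell(u)=\int_0^\infty\min\{\ell,|\{j:u_j>x\}|\}\,dx$. The second is the classical majorization theorem~\cite{HLP34}.
\end{proof}

\section{Reducing norms to convex budgets}\label{sec:reduce}

A \emph{budget system} is a list $g_1,\dots,g_m$ of convex, nondecreasing, piecewise-linear functions on $\R_+$ with $g_a(0)=0$. A nonempty set $S\subseteq\F$ is an \emph{$\alpha$-solution} if $\sum_j g_a(d(j,S)/\alpha)\le1$ for all $a$. The system is \emph{feasible} if it has a $1$-solution of size at most $k$. The next lemma repackages the threshold enumeration of~\cite{CS19,IS21}.

\begin{lemma}\label{lem:reduce}
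In polynomial time one can list budget systems with $m=O(\log n)$ such that one of them is feasible and each of its $\alpha$-solutions $S$ has $f(\vec d(S))\le(1+O(\e))\alpha\cdot\opt$. If $f$ is given as a maximum of $N$ ordered norms, one can take $m=N$.
\end{lemma}
\begin{proof}
Let $o_1\ge\dots\ge o_n$ be the costs in an optimal solution. Let $\POS$ contain $1$, and with each $\ell$ also $\lceil(1+\e)\ell\rceil$ if this is at most $n$. Let $\prev(\ell)$ be the largest member of $\POS$ not exceeding $\ell$. Then $\ell\le(1+\e)\prev(\ell)$.

Let $t_\ell$ be the least number of the form $o_1(1+\e)^{-x}$, with $x$ an integer, that is at least $\max\{o_{\prev(\ell)},\e o_1/n\}$. The vector $t$ is determined by the distance $o_1$ and a monotone sequence of $O(\log n)$ integers from a range of size $O(\log n)$. So there are polynomially many candidates for $t$, and we try them all.

Put $b_\ell=\e o_1+\sum_j(t_j-t_\ell)^+$. Since $t\ge o$, we have $\sum_j(o_j-t_\ell)^+\le b_\ell$. Claim~\ref{clm:major}, applied to $(o_{\prev(\ell)})_\ell$ and $o$ with $\lambda=1+\e$, gives
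\[
\ell t_\ell+b_\ell=\Top_\ell(t)+\e o_1\le(1+O(\e))\Top_\ell(o).
\]
Also, every $v\in\R_+^n$ satisfies $\Top_\ell(v)\le\ell t_\ell+\sum_j(v_j-t_\ell)^+$.

For general $f$, take $g_\ell(x)=(x-t_\ell)^+/b_\ell$ for $\ell\in\POS$. This system is feasible. For an $\alpha$-solution $S$, the vector $v=\vec d(S)/\alpha$ satisfies $\Top_\ell(v)\le(1+\e)\Top_{\prev(\ell)}(v)\le(1+O(\e))\Top_\ell(o)$ for all $\ell$, and Claim~\ref{clm:major} applies.

For $f=\max_a\sum_\ell\omega_{a\ell}\Top_\ell$, take $g_a(x)=\sum_\ell\omega_{a\ell}(x-t_\ell)^+\big/\sum_\ell\omega_{a\ell}b_\ell$ and add the same inequalities with weights $\omega_{a\ell}$.
\end{proof}

\section{Proxy costs: requests}\label{sec:proxy}

Fix a budget system. Let $r_0$ be a quarter of the least positive client--facility distance. Let $r_s=(1+\e)^sr_0$, and let $L$ be the least index for which $r_L$ is at least every client--facility distance. Set $r_{-1}=0$.

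A \emph{request} is a pair $q=(j,s)$ with $j\in\D$ and $0\le s\le L$. It has \emph{scale} $s$, \emph{ball} $B_q=\{i\in\F:d(i,j)\le r_s\}$, and weight vector $w(q)\in\R^m_+$ given by
\[
w_a(q)=g_a(r_s)-g_a(r_{s-1}).
\]
A set $S$ \emph{hits} $q$ if $S\cap B_q\ne\emptyset$, and \emph{covers} $q$ if $d(j,S)\le3r_s$. We will often use this consequence of the triangle inequality:
\begin{equation}\label{eq:tri}
\text{if $d(u,i)\le2r_s$, then $u$ covers every request of scale at least $s$ whose ball contains $i$.}
\end{equation}
Let $h$ be the least integer with $\e(1+\e)^{h-1}\ge4$.

\begin{claim}\label{clm:req}
\begin{enumerate}[(i),nosep]
\item The requests not hit by a $1$-solution have total $w_a$-weight at most $1$, for every $a$.
\item Let $S\ne\emptyset$ and $\beta\ge1$. If the requests not covered by $S$ have total $w_a$-weight at most $\beta$ for every $a$, then $S$ is a $3(1+\e)\beta$-solution.
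\item We have $r_{s+h}\ge3r_s$, and $w_a(j,s+h)\ge4w_a(j,s)$ whenever $s+h\le L$.
\end{enumerate}
\end{claim}
\begin{proof}
(i) For a $1$-solution $O$, the weights of the requests of $j$ that are not hit telescope to at most $g_a(d(j,O))$.

(ii) If $d(j,S)>0$, then $(j,0)$ is uncovered and $(j,L)$ is covered. Let $s$ be the largest uncovered scale of $j$. The uncovered weights of $j$ sum to $g_a(r_s)$, and $d(j,S)\le3(1+\e)r_s$. Now use $g_a(x/\beta)\le g_a(x)/\beta$.

(iii) The interval $[r_{s+h-1},r_{s+h}]$ has length at least $4r_s$ and lies to the right of $[r_{s-1},r_s]$, and $g_a$ is convex and nondecreasing.
\end{proof}

If a procedure below produces the empty set, we open one arbitrary facility.

\section{$k$-Clustering}

Our main results are the following.

\begin{theorem}\label{thm:norm}
Let $f$ be a monotone, symmetric norm given by a value oracle, and fix $\e>0$. Minimum-norm $k$-clustering admits
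\begin{enumerate}[(a),nosep]
\item a randomized polynomial-time $(7+\e)$-approximation;
\item a randomized $(3+\e)$-approximation running in time $|\I|^{O(\log n)}$;
\item a deterministic polynomial-time algorithm that opens $k+O(\log n)$ facilities and has cost at most $(3+\e)\opt$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:ordered}
For the maximum of $N$ ordered norms there is a randomized $(3+\e)$-approximation running in time $|\I|^{O(N)}$. In particular, ordered $k$-median has a randomized polynomial-time $(3+\e)$-approximation.
\end{theorem}

\subsection{Linear programming relaxation}

Given a set $S_0$ of open facilities and fractional openings $y\in[0,1]^\F$, define
\[
\Phi_a(S_0,y)=\sum_{q\text{ not covered by }S_0}w_a(q)\,\bigl(1-y(B_q)\bigr)^+ .
\]
For fixed $S_0$, upper bounds on $y(\F)$ and on the $\Phi_a(S_0,y)$ form a linear program of polynomial size. We prove three results, one in each of the next three subsections.

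\begin{theorem}[Rounding]\label{thm:round}
There is an integer $C=C(\e)\ge1$ with the following property. Given $S_0$, $y$ and $\beta\in[1,2]$ with $\Phi_a(S_0,y)\le\beta$ for all $a$, one can find in deterministic polynomial time a set $S$ with $|S|\le|S_0|+y(\F)+Cm$ that leaves uncovered $w_a$-weight at most $\beta+3\e$ for all $a$.
\end{theorem}

\begin{theorem}[Exact budget]\label{thm:exact}
Given a feasible budget system, one can find a $(3+O(\e))$-solution of size at most $k$ in randomized time $|\I|^{O(m)}$, where $|\I|$ includes the description of the system.
\end{theorem}

\begin{theorem}[Merging]\label{thm:merge}
Given $S\subseteq\F$ with $|S|\le k+K$, one can find in randomized time $2^{O(K)}|\I|^{O(1)}$ a set $S'$ with $|S'|\le k$ and $f(\vec d(S'))\le(1+O(\e))\bigl(2f(\vec d(S))+\opt\bigr)$.
\end{theorem}

\begin{proof}[{\bf Proof of Theorems~\ref{thm:norm} and~\ref{thm:ordered}}]
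We process every system listed by Lemma~\ref{lem:reduce}, keep the best output, and rescale $\e$. Theorem~\ref{thm:exact} gives part (b) and Theorem~\ref{thm:ordered}.

For a feasible system, Claim~\ref{clm:req}(i) shows that the LP $y(\F)\le k$, $\Phi_a(\emptyset,y)\le1$ has a solution. Theorem~\ref{thm:round} and Claim~\ref{clm:req}(ii) then give part (c). Applying Theorem~\ref{thm:merge} to the output of (c), with $K=O(\log n)$, gives part (a).
\end{proof}

\subsection{Deterministic rounding: proof of Theorem~\ref{thm:round}}\label{sec:round}

Assign to each client its nearest unit of $y$-mass, or all the mass if there is less than a unit. Split the facilities into polynomially many co-located \emph{pieces} of positive mass so that every assignment consists of whole pieces. We keep the notation $y_i$ for the mass of a piece. Opening a piece means opening its facility.

The algorithm starts with $S=S_0$, and it opens and deletes pieces. A piece is \emph{live} until it is deleted. A request is \emph{active} until $S$ covers it. For $q=(j,s)$, let $T_q$ be the set of live pieces that are assigned to $j$ and lie in $B_q$. Put $\mu_q=y(T_q)$ and $\delta_q=1-\mu_q$. Initially $\delta_q=(1-y(B_q))^+$. At all times the sets $T_{(j,s)}$ increase with $s$.

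Let $q$ be active of scale $s$, and let $i\in T_q$. The \emph{level} $\lev_q(i)$ is the number of scales $s'\in[s,s+2h]$ such that $i\in T_{q'}$ for some active $q'$ of scale $s'$. It lies between $1$ and $2h+1$ and never increases. Define the constants
\[
\kappa=\frac{\e}{2h+1},\qquad A=\frac{256}{\kappa},\qquad\theta=\frac{\kappa}{300},\qquad\Gamma=\frac{10A}{\theta},
\]
and the quantities
\[
\lambda_q=1+\kappa\sum_{i\in T_q}y_i\lev_q(i)\in[1,1+\e],\qquad
P_a=\sum_{q\text{ active}}w_a(q)\,\delta_q\lambda_q,\qquad
\gamma_a=\beta+3\e-P_a .
\]
We always have $\gamma_a<3$, and initially $\gamma_a\ge\e$. The potential is
\[
\Psi=(\text{number of openings performed})+(\text{live mass})+\sum_a\Gamma/\gamma_a .
\]

\noindent{\bf Algorithm.}
Repeat the following steps.
\begin{enumerate}[label=R\arabic*.,ref=R\arabic*,itemsep=2pt]
\item {\bf Cleaning.} Delete every live piece that lies in no $T_q$ with $q$ active. Stop if no live piece remains.

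\item\label{st:ptr} {\bf Pointers.} For each live $i$, define numbers $\pi(c,i)\in[0,1]$, initially $0$, as follows. Scan the active requests $q$ with $i\in T_q$ in order of nondecreasing scale. If $\sum_cy_c\pi(c,i)<\mu_q$ when $q$ is reached, raise some of the values $\pi(c,i)$ with $c\in T_q$ until the sum equals $\mu_q$. The final sum is $\mu(i)=\max\{\mu_q:q\text{ active},\,i\in T_q\}$.

\item\label{st:moves} {\bf Moves.} A \emph{move} $e$ opens at most one piece and then deletes a set $X_e$. It has a \emph{rate} $\rho_e>0$. There are two kinds.
\begin{itemize}[nosep]
\item For each live $c$ and each $\tau\in[0,1)$, a \emph{pivot move} opens $c$ and deletes $\{i:\pi(c,i)>\tau\}$. Its rate is $y_c$ times the measure of the set of $\tau$ that give this move.
\item Order the active requests by nonincreasing $\mu_q$, and give each live piece $i$ to the first $q$ with $i\in T_q$. For each $q$ that receives a piece and has $\delta_q>0$, an \emph{idle move} of rate $\delta_q$ opens nothing and deletes the pieces given to $q$.
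\end{itemize}

\item\label{st:split} {\bf Splitting.} For each pivot move $e$ with $y(X_e)>3A$, partition $X_e$ into parts of mass between $A$ and $3A$. This is possible because pieces have mass at most $1$. Replace $e$ by one move for each part $X$. That move opens the same piece, deletes $X$, and has rate $\rho_e\,y(X)/(y(X)-1)$.

\item\label{st:greedy} {\bf Greedy step.} An \emph{action} is a move, or the opening of one live piece with no deletion. Perform an action that keeps every $\gamma_a$ positive and does not increase $\Psi$.
\end{enumerate}

\paragraph{Analysis.}
We must show that step~\ref{st:greedy} is always possible. Before splitting, each live $c$ is opened at total rate $y_c$, and each live $i$ is deleted at total rate $\mu(i)+(1-\mu(i))=1$. Splitting replaces a term $\rho_e(1-y(X_e))$ by terms that sum to $-\rho_ey(X_e)$. Let $\chi_e=1$ if $e$ opens a piece and $\chi_e=0$ otherwise. After splitting we therefore have
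\begin{equation}\label{eq:count}
\sum_e\rho_e\bigl(\chi_e-y(X_e)\bigr)\le0 .
\end{equation}

Next consider the effect of a move $e$ on $\delta_q\lambda_q$, for an active $q$. Let $D_{e,q}\ge0$ be the decrease caused by the opening alone, so that $D_{e,q}=0$ for idle moves. If the opening covers $q$, then $D_{e,q}=\delta_q\lambda_q$, and we set $U_{e,q}=0$.

Otherwise let $G$ be the mass of the pieces of $T_q$ whose level drops because of the opening, and let $J=y(X_e\cap T_q)$. The opening lowers $\lambda_q$ to some $\lambda'\le\lambda_q-\kappa G$, so $D_{e,q}\ge\kappa\delta_qG$. Since levels are at least $1$, the deletion then adds at most
\[
(\delta_q+J)(\lambda'-\kappa J)-\delta_q\lambda'\le J\bigl(\lambda_q-\kappa(\delta_q+J+G)\bigr).
\]
Define the \emph{discount} of $e$ for $q$ as $\max\{\delta_q,G\}$ for a pivot move and $\max\{\delta_q,J\}$ for an idle move. The deletion adds at most
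\[
U_{e,q}:=J\,(\lambda_q-\kappa\cdot\text{discount})\ge0 .
\]
Put $U_e^a=\sum_qw_a(q)U_{e,q}$ and $D_e^a=\sum_qw_a(q)D_{e,q}$. Then $e$ changes $P_a$ by at most $U_e^a-D_e^a$. The next lemma is the heart of the analysis. We prove it after deducing the theorem.

\begin{lemma}\label{lem:drift}
For every $a$, the moves after splitting satisfy $\sum_e\rho_eD^a_e\ge(1+\kappa/128)\sum_e\rho_eU^a_e$.
\end{lemma}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:round}}]
Suppose first that $D_e^a>\theta\gamma_a$ for some $e$ and $a$. Performing only the opening of $e$ lowers $\Gamma/\gamma_a$ by at least $\frac{\Gamma\theta}{\gamma_a(1+\theta)}>1$, and it lowers no $\gamma_{a'}$. So this action is admissible in step~\ref{st:greedy}.

Now assume that $D^a_e\le\theta\gamma_a$ for all $e$ and $a$. For $U,D\in[0,\theta\gamma]$, separating the cases $U\ge D$ and $U<D$ gives
\begin{equation}\label{eq:barrier}
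\frac1{\gamma+D-U}-\frac1\gamma=\frac{U-D}{\gamma(\gamma+D-U)}\le\frac1{\gamma^2}\Bigl(\frac U{1-\theta}-\frac D{1+\theta}\Bigr).
\end{equation}
Define
\[
\Delta_e=\chi_e-y(X_e)+\sum_a\frac{\Gamma}{\gamma_a^2}\Bigl(\frac{U_e^a}{1-\theta}-\frac{D_e^a}{1+\theta}\Bigr).
\]
Since $\frac{1+\theta}{1-\theta}\le1+\kappa/128$, inequality~\eqref{eq:count} and Lemma~\ref{lem:drift} give $\sum_e\rho_e\Delta_e\le0$. Fix a move $e$ with $\Delta_e\le0$.

If $U^a_e\le\theta\gamma_a$ for all $a$, then $e$ is admissible by~\eqref{eq:barrier}. Otherwise the terms of $\Delta_e$ that involve $U$ sum to more than $\Gamma\theta/3>3A\ge y(X_e)$. Hence
\[
\chi_e-\sum_a\frac{\Gamma}{\gamma_a^2}\cdot\frac{D^a_e}{1+\theta}<0 .
\]
So $e$ is not idle, and its opening alone is admissible by~\eqref{eq:barrier} with $U=0$.

An action that deletes no piece and covers no new request raises $\Psi$ by $1$, so it is never chosen. The algorithm therefore stops after polynomially many iterations, each with polynomially many moves. At the end every active request has $\delta_q=\lambda_q=1$, so the uncovered $w_a$-weight is $P_a<\beta+3\e$. The number of openings is at most the initial value of $\Psi$, which is at most $y(\F)+\Gamma m/\e$. Take $C=\lceil\Gamma/\e\rceil$.
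\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:drift}}]
Until the last paragraph of the proof we consider the moves \emph{before} splitting. Fix an active $q=(j,s)$, and write $T,\mu,\delta,\lambda$ for $T_q,\mu_q,\delta_q,\lambda_q$. Let $q^+=(j,s+h)$, which we regard as inactive if $s+h>L$. Call $q$ \emph{exceptional} if $q^+$ is active and $\delta_{q^+}>\delta/2$. We claim that
\begin{equation}\label{eq:base}
\sum_e\rho_eU_{e,q}\le\mu\delta\lambda\le\sum_e\rho_eD_{e,q},
\end{equation}
and that the two outer sums differ by at least $\kappa\mu\delta/16$ unless $q$ is exceptional.

The openings of pieces in $T$ already give the right inequality. For the left one, write
\[
\sum_e\rho_eU_{e,q}=\sum_{i\in T}y_i\sum_{e:\ i\in X_e,\ e\text{ does not cover }q}\rho_e\,(\lambda-\kappa\cdot\text{discount}).
\]
For $i\in T$, lay out its unit deletion rate on $[0,1]$. First come the increments of the terms $y_c\pi(c,i)$, in the order in which step~\ref{st:ptr} makes them. The idle move comes last. The portion $[0,\mu]$ is created no later than the scan of $q$. Its pivots are thus within $2r_s$ of $i$, and they cover $q$ by~\eqref{eq:tri}. Only $(\mu,1]$ contributes to the inner sum, which proves~\eqref{eq:base}.

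Call a portion of $(\mu,1]$ \emph{good} if its moves cover $q$ or have discount at least $1/4$. If the good portion for $i$ has length $x_i$, then the left inequality in~\eqref{eq:base} has slack at least $\frac\kappa4\sum_{i\in T}y_ix_i$.

\smallskip\noindent\emph{Case 1: $\delta\ge1/4$.}
All of $(\mu,1]$ is good for every $i$, and the slack is at least $\kappa\mu\delta/4$.

\smallskip
From now on $\mu>3/4$. Call an active request $q'$ \emph{wide} if its scale is at most $s+2h$ and $y(T_{q'}\setminus T)\ge1/4$. Let $E$ be the set of pieces of $T$ that lie in $T_{q'}$ for some wide $q'$. We use the following observation.
\begin{itemize}
\item[$(*)$] Let $q'$ be active, of scale $s'\le s+2h$, with $T_{q'}\cap T\ne\emptyset$. Opening any $c\in T_{q'}$ either covers $q$ or lowers the level of every piece in $T_{q'}\cap T$.
\end{itemize}
Indeed, by~\eqref{eq:tri}, $c$ covers every request of scale at least $s'$ whose ball contains a piece of $T_{q'}$. If $s'\le s$, this includes $q$. If $s'>s$, then scale $s'$ no longer counts towards the levels of those pieces.

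\smallskip\noindent\emph{Case 2: $y(E)\ge1/4$.}
For each $i\in E$ fix a wide request $q'(i)$ with $i\in T_{q'(i)}$. By $(*)$, opening a piece $c\notin T$ decreases $\delta\lambda$ by at least $\kappa\delta\cdot y(\{i\in E:c\in T_{q'(i)}\})$. Summing over $c\notin T$ with rates $y_c$, the right inequality in~\eqref{eq:base} has slack at least $\kappa\delta\,y(E)/4\ge\kappa\delta/16$.

\smallskip
From now on $y(E)<1/4$, so $y(T\setminus E)>1/2$. Let $i\in T\setminus E$. Any portion of $(\mu,1]$ created while scanning a request $q'$ of scale at most $s+2h$ is good for $i$. To see this, note that $\mu_{q'}>\mu$ and $q'$ is not wide. Hence $y(T_{q'}\cap T)>1/2$, and by $(*)$ each pivot in $T_{q'}$ covers $q$ or has $G>1/2$.

\smallskip\noindent\emph{Case 3: $q^+$ is active and $\delta_{q^+}\le\delta/2$.}
We have $T\subseteq T_{q^+}$ and $\mu_{q^+}\ge\mu+\delta/2$. So the portion $(\mu,\mu+\delta/2]$ is created no later than the scan of $q^+$, and it is good for every $i\in T\setminus E$. The slack is at least $\frac\kappa4\cdot\frac12\cdot\frac\delta2=\kappa\delta/16$.

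\smallskip\noindent\emph{Case 4: $q^+$ is inactive.}
Every active $q'=(j',s')$ with $T_{q'}\cap T\neq\emptyset$ has $s'\le s+2h$. Otherwise $q^+$ exists and is covered, and $d(j',S)\le r_{s'}+r_s+3r_{s+h}\le3r_{s'}$, a contradiction. So for $i\in T\setminus E$, the whole pivot portion of $(\mu,1]$ is good.

Let $q^*$ be the first request in the order of step~\ref{st:moves} for which $Z=T_{q^*}\cap(T\setminus E)$ is nonempty. Then $\mu_{q^*}\ge\mu$ and $q^*$ is not wide, so $y(Z)>\frac34-\frac14-\frac14=\frac14$. All of $Z$ is given to $q^*$. The idle move of $q^*$, if present, therefore has $J>1/4$. Thus all of $(\mu,1]$ is good for every $i\in Z$, and the slack is at least $\kappa\delta/16$.

\smallskip
Every request that is not exceptional falls under one of these cases, which proves the claim.

Now fix $a$, and let $V=\sum_{q\text{ active}}w_a(q)\mu_q\delta_q$. For exceptional $q$, Claim~\ref{clm:req}(iii) gives
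\[
w_a(q)\mu_q\delta_q\le\tfrac12\,w_a(q^+)\mu_{q^+}\delta_{q^+}.
\]
The map $q\mapsto q^+$ is injective, so the exceptional requests contribute at most $V/2$ to $V$. Hence $\sum_e\rho_e(D^a_e-U^a_e)\ge\kappa V/32$ and $\sum_e\rho_eU^a_e\le(1+\e)V$.

Splitting does not lower the rate at which any piece is opened, so it does not lower $\sum_e\rho_eD_e^a$. The discount of a pivot move does not depend on the deleted set, so splitting multiplies $\sum_e\rho_eU_e^a$ by at most $1+2/A$. This sum therefore grows by at most $4V/A=\kappa V/64$, and it remains at most $2V$. After splitting we thus have $\sum_e\rho_e(D^a_e-U^a_e)\ge\kappa V/64\ge\frac{\kappa}{128}\sum_e\rho_eU^a_e$.
\end{proof}

\subsection{Opening only $k$ facilities: proof of Theorem~\ref{thm:exact}}\label{sec:exact}

Let $O$ be a $1$-solution with $|O|\le k$. For $i\in\F$ and $0\le s\le L$, let $v(i,s)\in\R^m_+$ be the total weight of the requests of scale less than $s$ whose ball contains $i$.

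A \emph{replacement} $M$ consists of distinct $o,o'\in O$, scales $s,s'$, and a facility $u$ with $d(u,o)\le2r_s$ and $d(u,o')\le2r_{s'}$. Its cost is $v(M)=v(o,s)+v(o',s')$. By~\eqref{eq:tri}, $v(M)$ bounds the weight of the requests that $\{o,o'\}$ hits and $u$ does not cover. For the analysis only, consider the LP
\begin{equation}\label{eq:pack}
\nu=\max\Bigl\{\sum_Mx_M:\ \sum_{M\ni o}x_M\le1\ \ \forall o\in O,\quad\sum_Mx_Mv_a(M)\le\e\ \ \forall a,\quad x\ge0\Bigr\}.
\end{equation}
We give one procedure for $\nu\ge4Cm$ and one for $\nu<4Cm$. The algorithm runs both and checks their outputs.

\paragraph{Many replacements.}
Suppose that $\nu\ge4Cm$, and let $x$ be an optimal extreme point. At most $2\nu$ of the constraints indexed by $O$ are tight, so $x$ has at most $2\nu+m\le3\nu$ positive entries. The replacements with $x_M\ge1/8$ therefore have total value at least $\nu/2$, and their total cost is at most $8\e$ in each coordinate. Take a maximal family of them whose pairs $\{o,o'\}$ are disjoint. Each member meets replacements of total value at most $2$, so the family has at least $\nu/4\ge Cm$ members. Keep exactly $Cm$ of them.

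Let $S_0$ be the set of their facilities $u$, and let $y$ be the indicator vector of the members of $O$ outside their pairs. Then
\[
|S_0|+y(\F)\le k-Cm\qquad\text{and}\qquad\Phi_a(S_0,y)\le1+8\e\quad\text{for all }a .
\]
The procedure tries all sets $S_0$ of size at most $Cm$, solves these inequalities for $y$, and applies Theorem~\ref{thm:round}. By Claim~\ref{clm:req}(ii), it finds a $(3+O(\e))$-solution of size at most $k$.

\paragraph{Few replacements.}
For a price vector $p\in\R^m_+$, let $\sigma(i)$ be the largest $s\le L$ with $p\cdot v(i,s)\le1/2$. It exists because $v(i,0)=0$. Say that $u$ \emph{dominates} $i$ if $d(u,i)\le2r_{\sigma(i)}$, and let $R(u)$ be the set of facilities that $u$ dominates.

\begin{lemma}\label{lem:prices}
If $\nu<4Cm$, there are an integer vector $p$, with $p_a\ge1/\e$ for all $a$ and $\|p\|_1=O(m)$, and a set $S_0\subseteq O$ of size $O(m)$, such that $O'=O\setminus S_0$ satisfies
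\[
|R(u)\cap O'|\le1\quad\text{for all }u\in\F,\qquad R(u)\cap O'=\emptyset\quad\text{for all }u\in S_0 .
\]
\end{lemma}
\begin{proof}
The dual of~\eqref{eq:pack} gives $z,p'\ge0$ with $\sum_oz_o+\e\sum_ap'_a=\nu$ and $z_o+z_{o'}+p'\cdot v(M)\ge1$ for every replacement $M$ of $o$ and $o'$. Let $p_a=\lceil2p'_a+1/\e\rceil$ and $X=\{o:z_o\ge1/4\}$. Both $\|p\|_1$ and $|X|$ are $O(m)$.

If $u$ dominates distinct $o,o'\in O$, then the scales $\sigma(o),\sigma(o')$ give a replacement with $p'\cdot v(M)\le1/2$. So $o$ or $o'$ lies in $X$. Hence $|R(u)\cap(O\setminus X)|\le1$ for every $u$.

Let $S_0$ consist of the members of $O$ dominated by some member of $X$. Then $X\subseteq S_0$ and $|S_0|\le2|X|$. No member of $X$ dominates a member of $O'$. A facility $u\in S_0\setminus X$ dominates itself, so it dominates no other member of $O\setminus X$.
\end{proof}

\noindent{\bf Algorithm.}
For each of the $2^{O(m)}|\F|^{O(m)}$ candidates for $(p,S_0)$, repeat the following steps $(2k)^{O(m)}$ times.
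\begin{enumerate}[label=E\arabic*.,ref=E\arabic*,itemsep=2pt]
\item {\bf Sampling.} Mark every request of scale $L$. Mark every other request $q$ independently with probability $1-(2k)^{-2p\cdot w(q)}$. Let $\Hc$ be the set of marked requests that $S_0$ does not hit. Let $\F'$ be the set of facilities $i$ that lie in $B_q$ for some $q\in\Hc$ of scale at most $\sigma(i)$.

\item\label{st:lp} {\bf Strengthened LP.} Find, if possible, a vector $y\in[0,1]^\F$ supported on $\F'$ with
\[
y(\F)\le k-|S_0|,\qquad\Phi_a(S_0,y)\le1\ \ \forall a,\qquad y(B_q)\ge1\ \ \forall q\in\Hc,\qquad y(R(u))\le1\ \ \forall u\in\F .
\]

\item {\bf Rounding.} Open $S_0$ and the facilities given by Lemma~\ref{lem:bf} below.
\end{enumerate}

\paragraph{Analysis.}
Fix the pair $(p,S_0)$ from Lemma~\ref{lem:prices}.

\begin{lemma}\label{lem:sample}
The LP in step~\ref{st:lp} is feasible with probability at least $\frac12(2k)^{-2\|p\|_1}$.
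\end{lemma}
\begin{proof}
By Claim~\ref{clm:req}(i), with probability at least $(2k)^{-2\|p\|_1}$ every marked request is hit by $O$.

Next let $o\in O$, and consider the requests of scale at most $\sigma(o)$ whose ball contains $o$. If $\sigma(o)=L$, one of them is always marked. Otherwise their total price is $p\cdot v(o,\sigma(o)+1)>1/2$, so the probability that none is marked is at most $1/(2k)$. Thus with probability at least $1/2$ every $o\in O$ has such a marked request $q(o)$. This event depends only on requests that $O$ hits, so it is independent of the first.

Suppose that both events occur. For $o\in O'$, any facility in $B_{q(o)}$ dominates $o$, so $S_0$ does not hit $q(o)$. Hence $O'\subseteq\F'$. Every request in $\Hc$ is hit by $O'$. So the indicator vector of $O'$ is feasible.
\end{proof}

\begin{lemma}\label{lem:classes}
The support $Y$ of any feasible $y$ can be partitioned into classes $Q$ such that $y(Q)=1$ and $R(u)\cap Y=Q$ for every $u\in Q$.
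\end{lemma}
\begin{proof}
We build the classes one at a time. Let $i\in Y$ be an unclassified facility with least $\sigma(i)$. Since $i\in\F'$, it lies in $B_q$ for some $q\in\Hc$ of scale at most $\sigma(i)$. Let $Q=B_q\cap Y$.

Every member of $Q$ dominates $i$. Within $Y$, a classified facility dominates only its own class, so all members of $Q$ are unclassified. Each therefore has $\sigma$-value at least $\sigma(i)$, and so the members of $Q$ dominate one another. For $u\in Q$ we get $1\le y(Q)\le y(R(u))\le1$, which proves both properties.
\end{proof}

\begin{lemma}\label{lem:bf}
In polynomial time one can choose one facility from each class so that these facilities, together with $S_0$, leave uncovered $w_a$-weight at most $1+\e$ for every $a$.
\end{lemma}
\begin{proof}
Let $q$ be a request of scale $s$ not covered by $S_0$. If $B_q\cap Y$ contains some $i$ with $\sigma(i)\le s$, then every member of the class of $i$ covers $q$, by~\eqref{eq:tri}. Call the other requests not covered by $S_0$ \emph{local}. For local $q$, the members of $B_q\cap Y$ dominate one another, so they lie in a single class.

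Let $W\in\R^m_+$ be the total weight of the local requests. For $i\in Y$, let $G_i\in\R_+^m$ be the weight of the local requests whose ball contains $i$. Then $W-\sum_iy_iG_i$ is at most $1$ in every coordinate. A choice with indicator vector $x$ leaves uncovered weight at most $W-\sum_ix_iG_i$. Moreover $G_i\le v(i,\sigma(i))$, so $\|G_i\|_1\le\e\,p\cdot G_i\le\e/2$.

We round as Beck and Fiala do~\cite{BF81}, starting from $x=y$. Suppose that $x$ has $t>0$ fractional entries. At most $t/2$ classes contain a fractional entry. Call $a$ \emph{critical} if the numbers $G_{i,a}$ over the fractional entries $i$ sum to more than $\e$. Fewer than $t/2$ indices are critical. So we can move the fractional entries along a line that preserves every class sum, and preserves $\sum_ix_iG_{i,a}$ for every critical $a$, until another entry becomes $0$ or $1$.

Once $a$ stops being critical, $\sum_ix_iG_{i,a}$ changes by at most $\e$ in total. The final $x$ is therefore the required choice.
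\end{proof}

\begin{proof}[{\bf Finishing the proof of Theorem~\ref{thm:exact}}]
If $\nu<4Cm$, then by Lemma~\ref{lem:sample}, with probability at least $1/2$ some repetition has a feasible LP. There are then $y(\F)\le k-|S_0|$ classes, so at most $k$ facilities are opened. Lemma~\ref{lem:bf} and Claim~\ref{clm:req}(ii) show that they form a $3(1+\e)^2$-solution.
\end{proof}

\subsection{Removing few facilities: proof of Theorem~\ref{thm:merge}}\label{sec:merge}

Assign each client to a nearest facility of $S$, and let $n(b)$ be the number of clients assigned to $b$. Discard the facilities with no clients. We may then assume that $|S|=k+K$ with $K\ge1$.

Let $O$ be an optimal solution, and map each $b\in S$ to a nearest member of $O$. Choose one representative in each nonempty fiber of this map. At least $K$ facilities are not representatives. Take $K$ of them together with their representatives. This gives facilities $b_1,\dots,b_t$, with $t\le2K$, that are mapped to at most $t-K$ members of $O$. Number them so that $\rho_\ell=d(b_\ell,O)$ is nonincreasing.

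Let $z^*_j=\rho_\ell$ if $j$ is assigned to $b_\ell$, and let $z^*_j=0$ for all other clients. Since $z_j^*\le d(j,S)+d(j,O)$, we have
\begin{equation}\label{eq:zstar}
f(z^*)\le f(\vec d(S))+\opt .
\end{equation}
We cannot afford to guess $b_1,\dots,b_t$. We guess their approximate sizes and radii, and search for any facilities that fit them.

\paragraph{Signatures.}
Let $\hat\rho_\ell$ be the least number of the form $\rho_1(1+\e)^{-x}$, with $x$ an integer, that is at least $\max\{\rho_\ell,\e\rho_1/n\}$. Let $N_\ell=n(b_1)+\dots+n(b_\ell)$. \emph{Block} $e$ consists of the indices $\ell$ with $2^e\le N_\ell<2^{e+1}$, and $t_e$ is its size. For $\ell$ in block $e$, let $\hat n_\ell$ be $n(b_\ell)$ rounded up to an integer multiple of $\e2^e/t_e$. The rounding adds at most $\e2^e$ within block $e$, so
\begin{equation}\label{eq:prefix}
\hat n_1+\dots+\hat n_\ell\le(1+2\e)N_\ell\qquad\text{for all }\ell .
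\end{equation}
The \emph{signature} $(\hat\rho_\ell,\hat n_\ell)_{\ell\le t}$ is determined by:
\begin{itemize}[nosep]
\item the number $t$ and the distance $\rho_1$;
\item a monotone sequence of $t$ exponents from a range of size $O(\log n)$;
\item the $O(\log n)$ block sizes, which sum to $t$;
\item the $t$ integer multipliers, which sum to at most $\sum_et_e(2/\e+1)=O(K)$.
\end{itemize}
So we can enumerate $2^{O(K)}|\I|^{O(1)}$ candidates that include it.

\paragraph{Search.}
A \emph{realization} of a signature consists of distinct $b'_1,\dots,b'_t\in S$ and a set $Z\subseteq\F$ with $|Z|\le t-K$, such that $n(b'_\ell)\le\hat n_\ell$ and $d(b'_\ell,Z)\le\hat\rho_\ell$ for all $\ell$. The true signature is realized by $b_1,\dots,b_t$ and their images in $O$.

We find a realization by color coding~\cite{AYZ95}. Color $S$ uniformly at random with $t$ colors. The facilities $b_1,\dots,b_t$ get distinct colors with probability $t!/t^t=2^{-O(K)}$. Form a directed graph whose nodes are triples consisting of a set of used colors, a set of filled indices, and a current facility $u\in\F$. An arc of length $1$ changes $u$. An arc of length $0$ fills a new index $\ell$ with a facility $b\in S$ of a new color, provided that $n(b)\le\hat n_\ell$ and $d(b,u)\le\hat\rho_\ell$.

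A path of length at most $t-K-1$ that starts with both sets empty and fills all indices gives a realization. Such a path exists if $b_1,\dots,b_t$ have distinct colors. The graph has at most $4^t|\F|$ nodes, and $2^{O(K)}$ colorings suffice.

\paragraph{Cost.}
For each realization found, let $S'=(S\setminus\{b'_1,\dots,b'_t\})\cup Z$. Then $|S'|\le k$. We return the best such set.

Consider a realization of the true signature. Let $z_j=\rho_\ell$ if $j$ is assigned to $b'_\ell$, and let $z_j=0$ for all other clients. Then
\[
d(j,S')\le d(j,S)+(1+\e)z_j+2\e\rho_1/n\qquad\text{for all }j .
\]
For each $x\geq0$, the indices $\ell$ with $\rho_\ell>x$ form a prefix. So~\eqref{eq:prefix} and Claim~\ref{clm:major} give $f(z)\le(1+2\e)f(z^*)$. The vector with all entries equal to $\rho_1/n$ has norm at most $f(\rho_1,0,\dots,0)\le f(z^*)$. Hence $f(\vec d(S'))\le f(\vec d(S))+(1+O(\e))f(z^*)$, and~\eqref{eq:zstar} completes the proof.\qed

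\section{A lower bound when facilities equal clients}\label{sec:hard}

When $\F=\D$, the $k$-center problem has a $2$-approximation, and one might hope for $2+\e$ for all norms. This fails under the Unique Games Conjecture (UGC), a proof of which has been announced in~\cite{OAIb}.

\begin{theorem}\label{thm:hard}
Assume the UGC. For every constant $\alpha<1+\sqrt2$, it is NP-hard to approximate minimum-norm $k$-clustering within $\alpha$, even if $\F=\D$ and the norm is the maximum of two ordered norms.
\end{theorem}

We use the following result of Bansal and Khot~\cite{BK10}. Under the UGC, for every integer $t\ge2$ and every $\xi>0$, it is NP-hard to distinguish two kinds of $t$-uniform hypergraph $(V,E)$.
\begin{itemize}[nosep]
\item \textsc{Yes}: there are disjoint sets $V_1,\dots,V_t\subseteq V$, each of size at least $(1-\xi)|V|/t$, such that every edge has at most one vertex in each of them.
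\item \textsc{No}: every vertex cover has size at least $(1-\xi)|V|$.
\end{itemize}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:hard}}]
Let $t$ be large and $\xi=t^{-3}$. We may assume that $|V|\ge t^3$. While some edge consists of unused vertices, declare $t-1$ of its vertices to be a \emph{hub} and call them used. The used vertices form a vertex cover. If more than $\xi|V|$ vertices remain unused, we can therefore answer \textsc{Yes}. Otherwise the number $\eta$ of hubs satisfies $(1-\xi)|V|\le(t-1)\eta\le|V|$.

Let $a=\sqrt2-1$, so that $2+a=1/a=1+\sqrt2$. (A close rational approximation serves equally well.) Create a point for each vertex, each edge and each hub, and one more point called the root. Join each edge to its vertices by links of length $1$. Join each hub to its vertices by links of length $a$, and to the root by a link of length $1$. Join each unused vertex to the root by a link of length $1+a$. We use the shortest-path metric. Every point is within distance $3$ of the root.

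The set $\D=\F$ has $M=t(|V|+1)$ copies of each edge point, $M'=t(M|E|+|V|+1)$ copies of each hub point, and one copy of every other point. Set
\[
k=\bigl\lfloor(1/t+\xi)|V|\bigr\rfloor+1,\qquad
f(v)=\max\Bigl\{\frac{\Top_M(v)}{M},\ \frac{\|v\|_1}{aM'\eta}\Bigr\}.
\]

In the \textsc{Yes} case, open the root and the set $V\setminus(V_2\cup\dots\cup V_t)$, which is a vertex cover of size at most $k-1$. Every edge point and every hub point is within distance $1$ of an open point. Each hub contains at most one vertex of $V_1$. So at least $|V_1|-\xi|V|\ge(1-O(1/t))\eta$ hubs contain one, and these hubs are within distance $a$ of an open point. Both terms of $f$ are therefore at most $1+O(1/t)$.

In the \textsc{No} case, consider a solution of value less than $2+a$. By the first term of $f$, every edge point is at distance less than $2+a$ from an open point. The vertices at distance less than $1+a$ from an open point thus form a vertex cover. An open edge point accounts for $t$ such vertices, and any other open point accounts for at most $t-1$. If $x$ open points are not edge points, then $tk-x\ge(1-\xi)|V|$. Hence
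\[
x\le(t+1)\xi|V|+t=O(\eta/t).
\]
A hub is at distance less than $1$ from the solution only if the hub or one of its vertices is open. So the second term of $f$ is at least $(1-O(1/t))/a$. In the \textsc{No} case, therefore, every solution has value at least $(1-O(1/t))(1+\sqrt2)$. Taking $t$ large enough proves the theorem.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AYZ95} N. Alon, R. Yuster, and U. Zwick. Color-coding. \emph{J. ACM}, 42(4), 1995.
\bibitem{BK10} N. Bansal and S. Khot. Inapproximability of hypergraph vertex cover and applications to scheduling problems. In \emph{ICALP}, 2010.
\bibitem{BF81} J. Beck and T. Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.}, 3(1), 1981.
\bibitem{BGH26} J. Byrka, Y. Guo, Y. Hu, S. Li, C. Wan, and Z. Wang. $k$-Clustering via iterative randomized rounding. arXiv:2604.06046, 2026.
\bibitem{BSS18} J. Byrka, K. Sornat, and J. Spoerhase. Constant-factor approximation for ordered $k$-median. In \emph{STOC}, 2018.
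\bibitem{CS18} D. Chakrabarty and C. Swamy. Interpolating between $k$-median and $k$-center: approximation algorithms for ordered $k$-median. In \emph{ICALP}, 2018.
\bibitem{CS19} D. Chakrabarty and C. Swamy. Approximation algorithms for minimum norm and ordered optimization problems. In \emph{STOC}, 2019. arXiv:1811.05022.
\bibitem{CGLSS25} V. Cohen-Addad, F. Grandoni, E. Lee, C. Schwiegelshohn, and O. Svensson. A $(2+\e)$-approximation algorithm for metric $k$-median. In \emph{STOC}, 2025.
\bibitem{DLP25} H. Dai, S. Li, and S. Peng. On tight FPT time approximation algorithms for $k$-clustering problems. arXiv:2512.04614, 2025.
\bibitem{GMS23} S. Gupta, J. Moondra, and M. Singh. Balancing notions of equity: trade-offs between fair portfolio sizes and achievable guarantees. arXiv:2311.03230, 2023.
\bibitem{HLP34} G. H. Hardy, J. E. Littlewood, and G. P\'olya. \emph{Inequalities}. Cambridge University Press, 1934.
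\bibitem{HS86} D. S. Hochbaum and D. B. Shmoys. A unified approach to approximation algorithms for bottleneck problems. \emph{J. ACM}, 33(3), 1986.
\bibitem{IS21} S. Ibrahimpur and C. Swamy. Minimum-norm load balancing is (almost) as easy as minimizing makespan. In \emph{ICALP}, 2021.
\bibitem{LS16} S. Li and O. Svensson. Approximating $k$-median via pseudo-approximation. \emph{SIAM J. Comput.}, 45(2), 2016.
\bibitem{OAIa} OpenAI. The approximation threshold for metric $k$-median. Preprint, github.com/openai/math, 2026.
\bibitem{OAIb} OpenAI. The Unique Games Theorem. Preprint, github.com/openai/math, 2026.
\bibitem{PS26} H. Pulyassary and C. Swamy. Adaptive sampling for minimum-norm $k$-clustering. arXiv:2607.12421, 2026.
\end{thebibliography}

\end{document}
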